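\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\p}{\partial}
\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\Pra}{\mathrm{Pr}}
\newcommand{\Nus}{\mathrm{Nu}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\yy}{\langle y\rangle}
\newcommand{\bu}{\mathbf u}
\newcommand{\be}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}

\title[Steady convection in a disk]{Boundary Layers and the $\Ra^{1/4}$ Law for Steady Rayleigh--B\'enard Convection in a Disk}
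\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct steady solutions of the 2D Boussinesq equations in a disk heated from below, with a motionless no-slip wall, whose Nusselt number grows like $\Ra^{1/4}$. The result holds for every sufficiently small, fixed Prandtl number and all large Rayleigh numbers. The solutions have the structure proposed by Pillow and Batchelor in the 1950s: an isothermal core of constant vorticity, enclosed by an attached boundary layer. The main step is a linear estimate, uniform in the Rayleigh number, based on the von Mises good unknown that Iyer and Masmoudi used for the Blasius layer. The profile here is neither monotone nor concave, and periodicity along the wall replaces these sign conditions.
\end{abstract}

\maketitle

\section{Introduction}

We study steady thermal convection in the unit disk $D\subset\mathbb R^2$, as described by the Boussinesq equations
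\begin{align}
&\Pra^{-1}\,\bu\cdot\nabla\bu+\nabla p=\Delta\bu+\Ra\,T\be_2,\qquad \dv\bu=0,\label{B:1}\\
&\bu\cdot\nabla T=\Delta T.\label{B:2}
\end{align}
Here $\Ra$ and $\Pra$ are the Rayleigh and Prandtl numbers. The wall is at rest, hot at the bottom and cold at the top:
\begin{equation}\label{B:3}
\bu=0,\qquad T=-x_2\qquad\text{on }\p D .
\end{equation}
The conductive state $\bu=0$, $T=-x_2$ is always a solution. The vertical heat flux of a solution, relative to this state, is the Nusselt number
\begin{equation}
\Nus:=1+\frac1\pi\int_D u_2T\,dx=\frac1\pi\int_D|\nabla T|^2\,dx .
\end{equation}

The growth of $\Nus$ as $\Ra\to\infty$ is a central question in the theory of convection. Pillow \cite{Pillow} and Batchelor \cite{Bat54,Bat56} proposed that a steady two-dimensional cell consists of an isothermal core of constant vorticity, surrounded by thin boundary layers. Pillow deduced the laminar law $\Nus\sim\Ra^{1/4}$. This description is formal, and the rigorous theory of heat transport has concentrated on upper bounds. A lower bound requires the construction of a solution far from the conductive state, with a boundary layer at a no-slip wall. Our two aims are to

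\begin{itemize}
\item[(1)] construct solutions of \eqref{B:1}--\eqref{B:3}, at fixed $\Pra$, whose Nusselt number grows like $\Ra^{1/4}$;
\item[(2)] prove that they have the Pillow--Batchelor structure, and identify the boundary layer and the vorticity of the core.
\end{itemize}

\subsection{Rescaling and Leading Order Profiles}

Set $R:=\Ra^{1/4}$, $\mu:=\Pra$ and $X:=Rx\in B_R$. Let $(r,\theta)$ be the polar coordinates of $X$, and let $y:=R-r$ be the distance to the wall. We write $X^\perp=(-X_2,X_1)$, $\nabla^\perp=(-\p_2,\p_1)$, and
\[
\bu(x)=R^2\,\nabla^\perp\psi(X),\qquad \omega:=\Delta\psi,\qquad V:=R\,\nabla^\perp\psi .
\]
The problem becomes
\begin{align}
&V\cdot\nabla\omega=\mu\,\dv(\nabla\omega+T\be_1), && \psi=\psi_r=0\ \text{ on }\p B_R,\label{S:1}\\
&V\cdot\nabla T=\Delta T, && T=-\sin\theta\ \text{ on }\p B_R.\label{S:2}
\end{align}

For small $\mu$, inertia dominates in \eqref{S:1}, and one expects nearly circular streamlines. Insert $V\approx u(y)X^\perp$ and $T\approx\re(i\Theta(y)e^{i\theta})$, average \eqref{S:1} in $\theta$, and let $R\to\infty$. This leads to
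\begin{equation}\label{ODE}
\Theta''=iu\Theta,\qquad u''=\tfrac12\im\Theta,\qquad \Theta(0)=1,\quad u(0)=0,\quad \Theta(\infty)=u'(\infty)=0.
\end{equation}
In Appendix \ref{app} we construct a solution $(u_*,\Theta_*)$ of \eqref{ODE} with $u_*\gtrsim\min(y,1)$. It defines two positive constants,
\begin{equation}
U_*:=u_*(\infty),\qquad c_*:=\int_0^\infty|\Theta_*'|^2\,dy .
\end{equation}

\subsection{Main Theorem}

\begin{theorem}[Steady convection at large Rayleigh number]\label{thm}
There are constants $\Pra_0>0$ and $C$ with the following property. Let
\[
0<\Pra\le\Pra_0,\qquad \Ra\ge\Pra^{-8}.
\]
Then \eqref{B:1}--\eqref{B:3} has a smooth solution for which the following hold.
\begin{itemize}
\item[(1)] The heat transport satisfies
\begin{equation}\label{main:1}
\big|\Ra^{-1/4}\,\Nus-c_*\big|\le C\,\Pra^{1/7}.
\end{equation}
\item[(2)] With $y=\Ra^{1/4}(1-|x|)$, we have throughout the disk
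\begin{align}
\big|\Ra^{-1/2}\bu(x)-u_*(y)\,x^\perp\big|&\le C\,\Pra^{1/7}\min(y,1),\label{main:2}\\
\big|T(x)-\re\big(i\Theta_*(y)e^{i\theta}\big)\big|&\le C\,\Pra^{1/7}.\label{main:3}
\end{align}
\item[(3)] There is a number $U$ with $|U-U_*|\le C\,\Pra^{1/7}$ such that, for every compact $K\subset D$ and every $n$,
\begin{equation}\label{main:4}
\big\|\operatorname{curl}\bu-2U\,\Ra^{1/2}\big\|_{L^\infty(K)}+\|T\|_{L^\infty(K)}\le C_{K,n}\,\Ra^{-n}.
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}
After decreasing $\Pra_0$, we obtain $\frac12c_*\Ra^{1/4}\le\Nus\le2c_*\Ra^{1/4}$ for each fixed $\Pra\le\Pra_0$ and all large $\Ra$. By \eqref{main:2} the wall shear has one sign, so the layer does not separate. Truncating the series of Appendix \ref{app} suggests $c_*\approx0.45$ and $U_*\approx0.76$. These values are not used.
\end{remark}

\begin{remark}
The proof uses both the circular shape and the smallness of $\Pra$. It does not cover convection between flat plates, where the layers leave the wall as plumes. We make no claim of uniqueness or dynamical stability.
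\end{remark}

\subsection{Existing Literature}

The circular container was studied by Weinbaum \cite{Weinbaum} through an Oseen-type approximation. The nearly circular ``flywheel'' motion at small $\Pra$ was found by Jones, Moore and Weiss \cite{JMW}. Proctor \cite{Proctor} analyzed the formal limit $\Pra\to0$ in circular geometry, and the averaging behind \eqref{ODE} comes from these two works. Busse and Clever \cite{BC} obtained an $\Ra^{1/4}$ law from an approximate model of this regime. These formal studies are the closest predecessors of Theorem \ref{thm}. For computations of steady rolls between no-slip plates, see \cite{WGD}.

On the rigorous side, convective steady states in a layer were obtained by bifurcation methods, for instance in \cite{Rab}. Upper bounds include $\Nus\lesssim\Ra^{1/2}$ between no-slip plates \cite{DC}, and $\Nus\lesssim\Ra^{5/12}$ between free-slip plates in two dimensions \cite{WD}. Velocity fields with large heat transport are constructed in \cite{TD}, but they are not required to solve the momentum equation. We know of no earlier proof that solutions of the Boussinesq equations with no-slip walls, at fixed $\Pra$, attain a power law in $\Ra$.

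Without buoyancy, Fei, Gao, Lin and Tao \cite{FGLT} constructed Navier--Stokes flows in a disk with a core of constant vorticity, when the wall motion is close to a rigid rotation. Related results are in \cite{DIN,JT}. In these works the wall speed does not vanish, so the boundary layer equation is uniformly parabolic. Our wall is motionless, and the equation degenerates along all of it.

Dividing by the background velocity is an established tool for steady boundary layers, see Guo and Nguyen \cite{GN}, Guo and Iyer \cite{GI}, and Gao and Zhang \cite{GZ}. We use it in the form given by Iyer and Masmoudi \cite{IM1,IM2}. From \cite[Sections 2, 3]{IM1} we take four ingredients: the good unknown, its viscous energy identity with a positive wall term, a weighted Hardy inequality, and the use of the \emph{true} velocity as divisor at top order. G\'erard-Varet and Maekawa \cite{GVM} showed by Fourier analysis that periodicity, with a small period, gives stability of shear layers without concavity. Small $\Pra$ plays a similar role here, but our estimate must allow backgrounds that depend on the tangential variable.

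\subsection{Notational Conventions}

Throughout,
\[
\ell:=\mu^{1/3}\ \text{is small},\qquad R\ge\ell^{-6},\qquad d:=\min(y,1),\qquad \yy:=1+y .
\]
The length $\ell$ is the thickness of a viscous sublayer. The core is $\cC:=\{r<R/2\}$, and $\cA:=B_R\setminus\cC$. We fix a smooth nonincreasing function $\kappa$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Then $\chi:=\kappa(4y/R-1)$ equals $1$ on $\cA$ and vanishes for $r\le R/4$.

Integrals are normalized by $\int g:=R^{-1}\int_{B_R}g\,dX$. We write $\|g\|^2:=\int|g|^2$ and $\|g\|_{H^1}:=\|g\|+\|\nabla g\|$. The angular mean of $g$ is $\bar g$. Integer subscripts on $\psi,\omega,T$ denote angular derivatives, as in $\psi_j:=\p_\theta^j\psi$, and $V_j:=R\nabla^\perp\psi_j$. A function is \emph{clamped} if it vanishes on $\p B_R$ together with its gradient. The words \emph{even} and \emph{odd} refer to $X\mapsto-X$.

Constants in $\lesssim$ and $\approx$ do not depend on $\ell$ or $R$. We write $A\lesssim\ell^{s-}$ if $A\le C_\gamma\ell^{s-\gamma}$ for every $\gamma>0$.

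\subsection{Overview of Strategy}

We prove a priori estimates near the profile $u_*$ and conclude by degree theory. The mean flow is controlled by the nondegeneracy of $(u_*,\Theta_*)$. The difficulty is in the non-radial part of $\psi$. It is small, but as $R\to\infty$ the tangential viscosity disappears, and the nonlinearity loses one $\theta$-derivative.

We therefore estimate $\psi_m$, for a large $m$, with the operator linearized around the solution itself. The unknown is $q=\psi_m/a$, where $a$ is the true angular velocity near the wall. Testing with $q$ controls the viscous energy with no loss of derivatives. In \cite{IM1}, the remaining terms are handled by the concavity of the Blasius profile and by a weight that decreases downstream. Neither is available on a closed wall. We use instead a second multiplier, essentially $\p_\theta^{-1}q$, which makes the transport term coercive. This is done in Section \ref{sec:lin}.

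Section \ref{sec:boot} sets up the bootstrap and proves decay away from the wall. Section \ref{sec:T} estimates the temperature, using a second good unknown, and verifies the hypotheses of the linear estimate. Section \ref{sec:close} closes the bootstrap and proves Theorem \ref{thm}. Appendix \ref{app}, which is independent of the rest, treats \eqref{ODE}.

\section{Abstract Linearized Vorticity Equation}\label{sec:lin}

\subsection{Formulation and Good Variables}

Let $\psi$ be any smooth clamped function, with $V=R\nabla^\perp\psi$ and $\omega=\Delta\psi$. Since $R\nabla^\perp\omega=\Delta V$, the linearized operator is
\begin{equation}
\cL\phi:=V\cdot\nabla\Delta\phi+R\nabla^\perp\phi\cdot\nabla\omega-\mu\Delta^2\phi
=\dv(V\Delta\phi-\phi\Delta V)-\mu\Delta^2\phi .
\end{equation}
We suppose given a splitting of $V$, and define the good unknown:
\begin{equation}\label{split}
V=aX^\perp+h,\qquad q:=\frac\phi a .
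\end{equation}
We have $\Delta(aX^\perp)=\Delta a\,X^\perp+2\nabla^\perp a$, $\dv(gX^\perp)=g_\theta$, and $a\Delta\phi-\phi\Delta a=\dv(a^2\nabla q)$. Hence
\begin{equation}\label{L:good}
\cL\phi=\p_\theta\dv(a^2\nabla q)-2\dv(\phi\nabla^\perp a)+\dv(h\Delta\phi-\phi\Delta h)-\mu\Delta^2\phi .
\end{equation}

\subsection{Norms and Embeddings}

We use the mixed norms
\[
[g]^2:=\sup_\theta\int_0^R\yy^2|g|^2\,\frac rR\,dr,\qquad
\|g\|_*^2:=\int_0^{2\pi}\sup_r\frac{|g|^2}{\yy}\,d\theta ,
\]
for which $\|fg\|\le[f]\,\|g\|_*$. The solution is measured in
\begin{equation}
\|\phi\|_\cX:=\|\nabla\phi\|+\ell^{1/2}\|\nabla\phi/d\|+\ell\|\nabla^2\phi\|+\|\phi/d\|_* .
\end{equation}

If $\bar g=0$, then $g=\frac1{2\pi}\int_0^{2\pi}(s-\pi)g_\theta(r,\theta+s)\,ds$. This formula defines $\p_\theta^{-1}$ on functions of zero mean, and shows that it is bounded in every rotation invariant norm. We also use freely that a supremum in $\theta$ costs one $\theta$-derivative. Interpolation on circles and H\"older's inequality give, for $0\le j<k$ and $0<\gamma<1$,
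\begin{equation}\label{interp}
\|\yy^n\p_\theta^jg\|\le\|\yy^{\frac{nk}{k-j}}g\|^{1-\frac jk}\|\p_\theta^kg\|^{\frac jk},\qquad
\|\yy^ng\|\le\|\yy^{n/\gamma}g\|^\gamma\|g\|^{1-\gamma}.
\end{equation}
For vectors and tensors, these are applied to the polar components.

\begin{lemma}
For $0<s\le\frac12$,
\begin{equation}\label{Hardy}
\|g\|\lesssim s^{1/2}\|\sqrt d\,g_r\|+s^{-1}\|dg\|.
\end{equation}
If $f=0$ on $\p B_R$, then
\begin{equation}\label{ell}
\|\nabla f\|+\|\yy\nabla^2f\|\lesssim\|\yy\Delta f\|.
\end{equation}
For any $f$ we have, pointwise in $r\ge R/4$,
\begin{equation}\label{ptw}
|\nabla^2f|\lesssim|\Delta f|+\frac{|\nabla f|+|\nabla f_\theta|}R,\qquad
|\nabla^3f|\lesssim|\nabla\Delta f|+\frac{|\nabla^2f|+|\nabla^2f_\theta|}R.
\end{equation}
\end{lemma}

\begin{proof}
Inequality \eqref{Hardy} is the Hardy inequality of \cite[Section 2.2]{IM1}. With $\tilde g=\kappa(y/s)g$, we have $\int\tilde g^2dy=-2\int y\tilde g\tilde g_y\,dy$. Thus $\|\tilde g\|\lesssim\|y\tilde g_y\|$, which is bounded by the right side of \eqref{Hardy}. So is the norm of $g$ on $y\ge s$.

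For \eqref{ell}, the classical Hardy inequality gives $\|\nabla f\|^2\le\|y\Delta f\|\|f/y\|\lesssim\|y\Delta f\|\|\nabla f\|$. Let $\varrho=1+(R^2-r^2)/2R\approx\yy$. Convexity of the disk gives $\|\nabla^2(\varrho f)\|\le\|\Delta(\varrho f)\|$. We conclude using $|\nabla\varrho|\le1$, $|\nabla^2\varrho|\lesssim R^{-1}$ and $\|f\|\lesssim R\|\nabla f\|$.

In \eqref{ptw}, every polar component with an angular index is bounded by the fraction. The purely radial component differs from $\Delta f$, respectively $\p_r\Delta f$, by one of these.
\end{proof}

\begin{definition}\label{def:adm}
Put $\eta:=\ell^{1/8}$. The splitting \eqref{split} is \emph{admissible}, with constant $\Lambda$, if $a$ is smooth, is constant for $r\le R/4$, and
\begin{align}
&\Lambda^{-1}d\le a\le\Lambda d,\qquad \|\nabla a\|_\infty+[\nabla a]\le\Lambda,\qquad[\nabla^2a]\le\eta^{-1},\label{A:1}\\
&|a_\theta|\le\eta d,\qquad\|a_\theta\|_\infty+[\nabla a_\theta]\le\eta\ell^{1/2},\label{A:2}\\
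&|h|\le\eta\ell^{3/2}d,\qquad[\Delta h]\le\eta\ell^{1/2}.\label{A:3}
\end{align}
\end{definition}

For the rest of this section the splitting is admissible, constants may depend on $\Lambda$, and $\phi$ is smooth and clamped with $\bar\phi=0$. Then $q$ is smooth up to the wall and vanishes there. We set
\[
I:=\|d\nabla q\|,\qquad E:=\|\sqrt d\,\nabla^2q\|,\qquad N:=I+\ell^{3/2}E,\qquad S:=E+\ell^{-1/2}\|\nabla q\| .
\]

\begin{lemma}\label{lem:emb}
We have
\begin{align}
&\|(d+\ell)\nabla q\|+R^{-1}\|dq\|+\ell^{1/2}\|q\|_*+\ell^{3/2}S\lesssim N,\label{E:1}\\
&\|q/\sqrt d\|_*+\|q\nabla a/d\|+\|q\nabla\bar a/d\|\lesssim\|\nabla q\|,\label{E:2}\\
&\|(d+\ell)^{-1/2}\nabla^2\phi\|\lesssim S,\qquad\|\phi\|_\cX\lesssim\ell^{-1/2}N,\label{E:3}\\
&\ell^3\int|\nabla^2a|\big(|\nabla q|^2+|q||\nabla^2q|\big)\lesssim\eta N^2.\label{E:4}
\end{align}
\end{lemma}

\begin{proof}
Taking $s=\ell$ in \eqref{Hardy} gives $\ell\|\nabla q\|\lesssim N$. This bounds the first and last terms of \eqref{E:1}.

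Since $\bar\phi=0$, the function $q$ has a zero on every circle. Hence $\int q^2d\theta\lesssim\int q_\theta^2\,d\theta$, and $\|dq\|\lesssim RI$. Together with $\sup_{r<R/2}q^2\le2\int_0^{R/2}|qq_r|\,dr$, this also shows that $\cC$ contributes at most $CI$ to $\|q\|_*$. In $\cA$, the Cauchy--Schwarz inequality gives
\[
q^2\lesssim\ell^{-1}\yy\int_0^y(d+\ell)^2q_y^2\,dy',\qquad q^2\le d\yy\int_0^yq_y^2\,dy'.
\]
These prove the bounds on $\|q\|_*$ and $\|q/\sqrt d\|_*$. For the other terms in \eqref{E:2}, use the classical Hardy inequality on $y<1$, and the bound $[\nabla a]\|q/\sqrt d\|_*$ on $y>1$.

Estimate \eqref{E:3} follows by differentiating $\phi=aq$. Here we use $\|q\nabla a\|\lesssim\|q\|_*$ and $\|q\nabla^2a/\sqrt d\|\lesssim\eta^{-1}\|\nabla q\|$. The last bound also controls the second term of \eqref{E:4} by $\eta^{-1}\ell^{1/2}N^2$.

For the first term of \eqref{E:4}, let $g$ be a function of $y\in(0,3R/4)$, and put $M=\|\sqrt d\,g'\|_{L^2}+\|g\|_{L^2}$. Integrating $(dg^2)'$ gives $\sup dg^2\lesssim\|g\|_{L^2}M$. The identity $\int_0^1g^4dy=g(1)^4-4\int_0^1yg^3g'dy$ then gives
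\[
\|g\|_{L^4}^2\lesssim\|\sqrt d\,g\|_{L^\infty}M\lesssim\|g\|_{L^2}^{1/2}M^{3/2}.
\]
We apply this to $\nabla q$ on each ray and integrate in $\theta$:
\[
\int|\nabla^2a||\nabla q|^2\lesssim\eta^{-1}\|\nabla q\|^{1/2}(E+\|\nabla q\|)^{3/2}\lesssim\eta^{-1}\ell^{-11/4}N^2=\eta\ell^{-3}N^2.\qedhere
\]
\end{proof}

\subsection{Energy Estimates}

\begin{proposition}\label{prop:lin}
Let the splitting \eqref{split} be admissible, and let $\ell$ be small in terms of $\Lambda$. If $\phi$ is smooth and clamped, $\bar\phi=0$, and $\cL\phi=\dv G$, then
\begin{equation}
\|\phi\|_\cX\lesssim\ell^{-1/2}\Big\|\frac G{d+\ell}\Big\|.
\end{equation}
\end{proposition}

\begin{proof}
Let $\Gamma:=\|G/(d+\ell)\|$ and $\tilde G:=G-h\Delta\phi+\phi\Delta h$. By \eqref{L:good}, \eqref{A:3} and Lemma \ref{lem:emb},
\begin{equation}\label{eq:q}
\p_\theta\dv(a^2\nabla q)-2\dv(\phi\nabla^\perp a)-\mu\Delta^2\phi=\dv\tilde G,\qquad
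\Big\|\frac{\tilde G}{d+\ell}\Big\|\lesssim\Gamma+\eta N.
\end{equation}

\emph{Step 1: the multiplier $q$.} The first two terms of \eqref{eq:q} produce
\[
\int q\,\p_\theta\dv(a^2\nabla q)=-\int aa_\theta|\nabla q|^2=O(\eta I^2),\qquad
2\int\phi\nabla^\perp a\cdot\nabla q=\frac12\int\nabla^\perp a^2\cdot\nabla q^2=0 .
\]
On the wall, $a_r<0$ and $\Delta\phi=2a_rq_r$. Since $\phi$ is clamped, $\int\Delta\phi\,\Delta q=\int\nabla^2\phi:\nabla^2q$. Moreover
\[
\nabla^2\phi:\nabla^2q=a|\nabla^2q|^2+\nabla a\cdot\nabla|\nabla q|^2+q\,\nabla^2a:\nabla^2q .
\]
Integrating by parts, and adding the two wall terms $-2a_rq_r^2$ and $a_rq_r^2$, we find
\[
\int q\,\Delta^2\phi=\int a|\nabla^2q|^2+\int_0^{2\pi}|a_r|\,q_r^2\big|_{r=R}\,d\theta-\int\Delta a\,|\nabla q|^2+\int q\,\nabla^2a:\nabla^2q .
\]
In view of \eqref{E:1} and \eqref{E:4}, this yields
\begin{equation}\label{en:1}
\ell^3E^2\lesssim\eta N^2+\Gamma N.
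\end{equation}

\emph{Step 2: a regularized quotient.} Let $b:=\bar a+\ell\approx d+\ell$ and $\tilde q:=\phi/b$. This function is clamped and has zero mean. Write $\tilde q=q+\beta q$, with $\beta=(a-\bar a-\ell)/b$. Then
\[
d|\beta|\lesssim\eta d+\ell,\qquad
d|\nabla\beta|\lesssim|\nabla(a-\bar a)|+\frac{|a-\bar a|}d|\nabla\bar a|+\frac\ell d|\nabla\bar a| .
\]
The first two terms in the last sum have $[\,\cdot\,]$-norm $O(\eta\ell^{1/2})$, by \eqref{A:2} and Hardy's inequality on $y<1$. Hence \eqref{E:1} and \eqref{E:2} give
\begin{equation}\label{qt:1}
\|d\nabla(\tilde q-q)\|\lesssim\eta N+\ell\|\nabla q\|.
\end{equation}
Also $\|\nabla\tilde q\|\lesssim\|\nabla q\|$, by \eqref{E:2}. Differentiating $\phi=b\tilde q$ twice, and using $|\tilde q|\lesssim|q|$ and \eqref{E:3}, we arrive at
\begin{equation}\label{qt:2}
\|(d+\ell)\nabla\tilde q\|\lesssim N,\qquad\|(d+\ell)^{1/2}\nabla^2\tilde q\|\lesssim S.
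\end{equation}

\emph{Step 3: the multiplier $\varphi:=\p_\theta^{-1}\tilde q$.} This function is clamped and also obeys \eqref{qt:2}. By \eqref{qt:1}, the transport term is now coercive:
\[
\int\varphi\,\p_\theta\dv(a^2\nabla q)=\int a^2\nabla q\cdot\nabla\tilde q\ge\Lambda^{-2}I^2-CI\big(\eta N+\ell\|\nabla q\|\big).
\]
The viscous term is bounded by $\mu\int|\Delta\phi||\Delta\varphi|\lesssim\ell^3S^2$. Next, $\nabla^\perp a\cdot\nabla\varphi=(a_r\tilde q-a_\theta\varphi_r)/r$ is supported in $r\ge R/4$, so
\[
\Big|\int\phi\nabla^\perp a\cdot\nabla\varphi\Big|\lesssim R^{-1/2}[\nabla a]\|q\|_*^2+\eta R^{-1}\|dq\|\|d\nabla\varphi\|\lesssim\eta N^2 .
\]
Altogether,
\[
I^2\lesssim\ell^3E^2+\ell^2\|\nabla q\|^2+\eta N^2+\Gamma N.
\]
By \eqref{Hardy} with $s=K\ell$, we have $\ell^2\|\nabla q\|^2\lesssim K\ell^3E^2+K^{-2}I^2$. We fix $K$ large, absorb the last term, and insert \eqref{en:1}. The result is $N^2\lesssim\eta N^2+\Gamma N$. Thus $N\lesssim\Gamma$, and \eqref{E:3} finishes the proof.
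\end{proof}

\section{The Nonlinear Problem}\label{sec:boot}

\subsection{Homotopy and Bootstrap Hypotheses}

We first state what is needed from Appendix \ref{app}. Let $L^2_n$ and $H^2_n$ be the spaces on $(0,\infty)$ with weight $\yy^n$. Let $Y$ be the space of real functions $u$ for which $u/d$ is bounded and continuous on $[0,\infty)$, with $\|u\|_Y=\sup|u|/d$. For $u\approx d$, let $\Theta[u]$ be the decaying solution of $\Theta''=iu\Theta$ with $\Theta(0)=1$. Near $u_*$, the map $u\mapsto\Theta[u]$ is smooth from $Y$ into every $H^2_n$. We denote its derivative at $u_*$ by $\Theta^{\rm lin}$, and define
\begin{equation}\label{def:K}
\cG g(y):=\int_0^\infty\min(y,s)g(s)\,ds,\qquad \cK v:=-\tfrac12\cG\im\Theta^{\rm lin}v .
\end{equation}
By Proposition \ref{prop:ODE}, $1-\cK$ is invertible on $Y$. The linearized mean buoyancy,
\[
f[u]:=-\tfrac12\im\big(\Theta_*+\Theta^{\rm lin}(u-u_*)\big),
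\]
satisfies $\cG f[u]=u_*+\cK(u-u_*)$.

Now let $\psi$ be even and clamped, and let $T$ be the solution of the linear problem \eqref{S:2}. Then $T$ is odd and $|T|\le1$. The mean angular velocity and its profile are
\[
\Omega(r):=R\,\bar\psi_r/r,\qquad u(y):=\Omega\big(R-\min(y,R/2)\big).
\]
For $0\le t\le1$ we consider
\begin{equation}\label{hom}
V\cdot\nabla\omega=\mu\dv(\nabla\omega+F),\qquad F:=t\,T\be_1+(1-t)\,\kappa(16y/R)\,f[u](y)\,\be_r .
\end{equation}
At $t=1$ this is \eqref{S:1}. Since $\p_\theta\p_1=\p_1\p_\theta-\p_2$ and $\p_\theta\p_2=\p_2\p_\theta+\p_1$, we have for $j\ge1$
\begin{equation}\label{Fj}
\p_\theta^j\dv F=\dv F^{(j)},\qquad|F^{(j)}|\lesssim t\sum_{i\le j}|T_i| .
\end{equation}

Let $\psi_*$ be the radial clamped function with $\nabla\psi_*=u_*(y)X/R$, and fix $m:=100$. The bootstrap hypotheses are
\begin{equation}\label{boot}
|\nabla(\psi-\psi_*)|+|\nabla\psi_2|\le\delta\,d\quad\text{in }B_R,\qquad\|\psi_m\|_\cX\le\ell^2|\log\ell| .
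\end{equation}

\begin{proposition}\label{prop:apriori}
There is a universal $\delta>0$ such that, for small $\ell$ and all $t\in[0,1]$, every smooth, even, clamped solution of \eqref{hom} which satisfies \eqref{boot} obeys
\begin{equation}\label{improved}
|\nabla(\psi-\psi_*)|+|\nabla\psi_2|\lesssim\ell^{3/7}d,\qquad\|\psi_m\|_\cX\lesssim\ell^2 .
\end{equation}
\end{proposition}

We fix such a solution until the proof of this proposition in Section \ref{sec:close}. For small $\delta$, the first hypothesis in \eqref{boot} implies
\begin{equation}\label{stream}
|\nabla\psi|\lesssim1,\qquad\psi_r\approx d\ \text{ in }\cA,\qquad1-\psi\approx\yy\ \text{ in }B_R .
\end{equation}
The second implies
\begin{equation}\label{high}
\|\psi_j\|_\cX\lesssim\ell^{2-},\qquad1\le j\le m .
\end{equation}

\subsection{Decay Away from the Wall}

The next lemma is a Saint-Venant estimate, obtained by hole-filling across closed streamlines. It is important that the constant does not depend on the diffusivity.

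\begin{lemma}\label{lem:SV}
Let $0<\lambda\le1$ and $V\cdot\nabla g=\lambda\dv(\nabla g+P)$ in $B_R$. Then, for every $n$,
\[
\|\yy^n\nabla g\|\le C_n\big(\|\nabla g\|+\|\yy^{n+1}P\|\big).
\]
\end{lemma}

\begin{proof}
Put $\sigma=-\psi$ and $J=\nabla g+P$. By \eqref{stream}, there is $c_0>0$ such that for integers $1\le j\le c_0R$, the band $\Sigma_j=\{j<\sigma<j+1\}$ lies in $\cA$, and $\psi_r\approx1$ there.

Take a fixed bump function of integral one, translate it to a function $\beta$ supported in $(j,j+1)$, and let $M(\theta)=\int g\,\beta(\sigma)\psi_r\,dr$. This is an average of $g$ along a ray, so $\|g-M\|_{\Sigma_j}\lesssim\|g_r\|_{\Sigma_j}$. The equation gives
\[
M'=\int\beta(\sigma)(\psi_rg_\theta-\psi_\theta g_r)\,dr
=\frac\lambda R\,\p_\theta\int\beta(\sigma)\,J\cdot\be_\theta\,dr-\lambda\int J\cdot\nabla\big(\beta(\sigma)\big)\frac rR\,dr .
\]
Apply the Poincar\'e inequality in $\theta$ to $M-\frac\lambda R\int\beta J\cdot\be_\theta\,dr$. We obtain a constant $m_j$ with
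\[
\|g-m_j\|_{\Sigma_j}\lesssim\|\nabla g\|_{\Sigma_j}+\|P\|_{\Sigma_j}.
\]

Now test the equation with $(1-\kappa(\sigma-j+1))^2(g-m_j)$. The transport term vanishes because $V\cdot\nabla\sigma=0$, and $\lambda$ cancels. For $e_j:=\|\nabla g\|^2_{\{\sigma>j\}}$, this gives
\[
e_{j+1}\le C(e_j-e_{j+1})+C\|P\|^2_{\{\sigma>j\}},\qquad\text{so}\qquad e_{j+1}\le\tfrac C{C+1}e_j+\|P\|^2_{\{\sigma>j\}}.
\]
By iteration, $e_j\le C_nj^{-2n-2}(\|\nabla g\|^2+\|\yy^{n+1}P\|^2)$. Since $\yy\lesssim R$, we have $\|\yy^n\nabla g\|^2\lesssim\|\nabla g\|^2+\sum_{j\le c_0R}j^{2n}e_j$, and the lemma follows.
\end{proof}

Let $c$ be the mean value of $\omega$ over $\cC$, and put
\[
U:=\frac{Rc}2=\Omega(R/2)\approx1,\qquad\tilde\psi:=\psi-\frac c4(r^2-R^2).
\]
Thus $V=UX^\perp+R\nabla^\perp\tilde\psi$, $\Delta\tilde\psi=\omega-c$, and $\tilde\psi_j=\psi_j$ for $j\ge1$.

\begin{lemma}\label{lem:decay}
For all $n$ and $k$,
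\begin{align}
&\|\yy^nT\|+\|\yy^n\nabla T\|+\|\yy^n(\omega-c)\|+\|\yy^n\nabla\omega\|\le C_n,\label{decay}\\
&|\nabla^kT|+|\nabla^k(\omega-c)|\le C_{k,n}R^{-n}\qquad\text{for }r\le\tfrac34R.\label{core:1}
\end{align}
If $t=1$, then $\frac34$ may be replaced by any fixed number less than $1$.
\end{lemma}

\begin{proof}
Let $T^b:=-\kappa(y)\sin\theta$. By \eqref{boot}, $|V\cdot\nabla T^b|\lesssim1$. Testing \eqref{S:2} with $T-T^b$ gives
\[
\|\nabla T\|^2=\int\nabla T\cdot\nabla T^b-\int T\,V\cdot\nabla T^b,
\]
so $\|\nabla T\|\lesssim1$. Lemma \ref{lem:SV} now bounds $\|\yy^n\nabla T\|$. If $g$ has mean zero over $\cC$, the Poincar\'e inequality in $\cC$ and Hardy's inequality in $y$ give $\|\yy^ng\|\le C_n\|\yy^{n+1}\nabla g\|$. This applies to the odd function $T$. In particular $\|\yy^nF\|\le C_n$.

The same argument applies to $\omega-c$ once we know that $\|\nabla\omega\|\lesssim1$. Let $H$ be harmonic with $H=\omega$ on the wall. There $|\omega_2|\le\delta$, by \eqref{boot}. By scaling, $\|\nabla H\|\lesssim R^{-1/2}$ and $\|\nabla^2H\|\lesssim R^{-3/2}$. Testing \eqref{hom} with $\omega-H$ gives
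\[
\mu\int(\nabla\omega+F)\cdot\nabla(\omega-H)=\int(V\cdot\nabla\omega)H .
\]
Radial functions do not contribute to the nonlinearity, so
\[
V\cdot\nabla\omega=R\,\dv\dv\big(\nabla\psi\otimes\nabla^\perp\psi-\nabla\bar\psi\otimes\nabla^\perp\bar\psi\big).
\]
This tensor vanishes to second order on the wall. After two integrations by parts,
\[
\Big|\int(V\cdot\nabla\omega)H\Big|\lesssim R\,\|\nabla(\psi-\bar\psi)\|\,\|\nabla^2H\|\lesssim R^{-1/2}\le\mu .
\]
Hence $\|\nabla\omega\|\lesssim1$, and \eqref{decay} is proved.

For $r<\frac78R$ we have $F=tT\be_1$, and this holds everywhere if $t=1$. Since $|\nabla\psi|+|T|\lesssim1$ and $\mu^{-1}\le R$, the interior estimates for the Stokes and Laplace equations bound each derivative of $\omega$ and $T$, on a proportionally smaller disk, by a power of $R$. Interpolating with \eqref{decay} gives \eqref{core:1}.
\end{proof}

\begin{lemma}\label{lem:low}
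We have $\|\nabla\tilde\psi\|+[\nabla^2\tilde\psi]\lesssim1$, and
\begin{align}
&|\psi_j|\lesssim\ell^{2-}d,\qquad[\nabla^2\psi_j]\lesssim\ell^{1-}, &&1\le j\le m-2,\label{low:1}\\
&|\nabla\psi_j|\lesssim\ell^{3/2-}, &&1\le j\le m-1,\label{low:2}\\
&|\nabla^k\tilde\psi_j|\lesssim\ell^{2-}R^{-k}\quad\text{in }\cC, &&0\le j\le m,\quad1\le k\le3.\label{core:2}
\end{align}
\end{lemma}

\begin{proof}
Let $1\le j\le m-1$. By \eqref{high}, \eqref{decay} and the first inequality in \eqref{interp}, $\|\yy^n\omega_j\|\le C_n$. Since $\|\omega_j\|\lesssim\ell^{1-}$, the second inequality in \eqref{interp} gives $\|\yy\omega_j\|\lesssim\ell^{1-}$. Now \eqref{ell} gives the bounds on $\|\nabla\tilde\psi\|$, $[\nabla^2\tilde\psi]$ and $[\nabla^2\psi_j]$.

Let $j\le m-2$ and $L=\ell^{-\gamma}$, with $\gamma>0$ small. For $y\le L$,
\[
|\psi_j|\lesssim d\,L^{1/2}\|\psi_{j+1}/d\|_*\lesssim L^{1/2}\ell^{2-}d .
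\]
On the disk $\{y\ge L\}$ we compare with the radial potential of $\hat\omega(r):=\sup_\theta|\omega_j|$, which satisfies $\|\yy^n\hat\omega\|\le C_n$. Since $r\log(R/r)\lesssim y\sqrt{r/R}$, the maximum principle gives
\[
|\psi_j|\le\sup_{y=L}|\psi_j|+\int_0^{R-L}r\log\frac Rr\;\hat\omega\,dr\lesssim L^{1/2}\ell^{2-}+C_nL^{2-n}.
\]
Taking $n$ large proves \eqref{low:1}.

By \eqref{low:1} with $j=1$, and by \eqref{core:1} for the radial part, the oscillation of $\tilde\psi$ on $r\le\frac34R$ is $\lesssim\ell^{2-}$. Its Laplacian obeys \eqref{core:1}. Interior estimates therefore give $|\nabla^k\tilde\psi|\lesssim\ell^{2-}R^{-k}$ in $\cC$ for every $k\ge1$, which implies \eqref{core:2}.

Finally, on each ray in $\cA$ we have $|\nabla\psi_j|^2\le2\int|\nabla\psi_j||\nabla^2\psi_j|\,dr$. Together with \eqref{high} and \eqref{core:2}, this gives \eqref{low:2}.
\end{proof}

\section{Estimates on the Temperature and the Background}\label{sec:T}

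We choose the splitting $V=aX^\perp+h$ given by
\begin{equation}\label{ah}
a:=U+\chi\frac Rr\tilde\psi_r,\qquad h:=(1-\chi)R\nabla^\perp\tilde\psi-\chi\frac Rr\psi_1\be_r .
\end{equation}
In $\cA$, $a=R\psi_r/r$ is the true angular velocity. By \eqref{stream} and Lemma \ref{lem:low},
\begin{equation}\label{ah:1}
a\approx d,\qquad|h|\lesssim\ell^{2-}d .
\end{equation}

\subsection{Temperature Below Top Order}

Let $\cD:=V\cdot\nabla-\Delta$, so that $\cD W=\p_\theta(aW)+\dv(hW)-\Delta W$.

\begin{lemma}\label{lem:D}
If $W$ is odd, vanishes on the wall, and $\cD W=g+\dv P$, then $\|W\|_{H^1}\lesssim\|g\|+\|P\|$.
\end{lemma}

\begin{proof}
Let $M=\|g\|+\|P\|$. Testing with $W$ gives $\|\nabla W\|^2\le M\|W\|_{H^1}$. Testing with $\p_\theta^{-1}W$, for which the diffusion term vanishes, gives
\[
\int aW^2\lesssim\|W\|\|\nabla W\|+M\|W\|_{H^1}.
\]
It remains to use $\|W\|^2\lesssim\int aW^2+\|\nabla W\|^2$.
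\end{proof}

\begin{lemma}\label{lem:T}
For $1\le i\le j\le m$ with $i\le m-1$,
\begin{equation}\label{comm:T}
\|V_i\cdot\nabla T_{j-i}\|\lesssim\ell\,(1+\|T_j\|_{H^1}).
\end{equation}
Moreover $\|T_{m-1}\|_{H^1}+[T_1]+[\nabla T]+[\nabla^2T]\lesssim1$.
\end{lemma}

\begin{proof}
By \eqref{core:1} and \eqref{core:2}, the core contributes $O(R^{-n})$ to \eqref{comm:T}. In $\cA$, with $k=j-i$,
\[
|V_i\cdot\nabla T_k|\lesssim|\nabla\psi_i||T_{k+1}|+|\psi_{i+1}||\nabla T_k| .
\]
The first product is handled by \eqref{low:2}. If $i+1\le m-2$, the second is handled by \eqref{low:1}. Otherwise $k\le2$ and $j\ge m-2$. In that case \eqref{high}, \eqref{decay} and \eqref{interp} bound it by
\[
\|\psi_{i+1}\|_*[\nabla T_k]\lesssim\ell^{2-}(1+\|\nabla T_j\|).
\]
This proves \eqref{comm:T}.

We have $\cD T_j=-\sum_{i=1}^j\binom jiV_i\cdot\nabla T_{j-i}$ and $\|\cD T^b_j\|\lesssim1$. For $j=m-1$, Lemma \ref{lem:D} applied to $T_j-T^b_j$ gives $\|T_{m-1}\|_{H^1}\lesssim1$. By \eqref{interp}, all weighted norms of $T_j$ and $\nabla T_j$ with $j\le m-2$ are then bounded. Hence $\|\yy\Delta T_j\|=\|\yy\p_\theta^j(V\cdot\nabla T)\|\lesssim1$ for $j=0,1$. We finish by applying \eqref{ell} to $T_j-T^b_j$.
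\end{proof}

\subsection{Admissibility of the Background}

Define $Q(f,g):=R(\nabla^\perp f\cdot\nabla)\nabla g$. The difference $\dv Q(f,g)-R\nabla^\perp f\cdot\nabla\Delta g$ is antisymmetric in $(f,g)$, so it cancels in symmetric sums. In $\cA$,
\begin{equation}\label{Q}
|Q(f,g)|\lesssim|\nabla f|\big(|\nabla g|+|\nabla g_\theta|\big)+|f_\theta||\nabla^2g| .
\end{equation}
In the core, \eqref{core:2} gives $\|Q(\tilde\psi_i,\tilde\psi_k)\|_{\cC}\lesssim R^{-3/2}$ for $i,k\le m$.

\begin{lemma}\label{lem:adm}
The splitting \eqref{ah} is admissible, with a universal constant $\Lambda$. Moreover,
\begin{equation}\label{fluct}
|\nabla\psi_1|+|\nabla\psi_2|\lesssim\ell^{3/7}d .
\end{equation}
\end{lemma}

\begin{proof}
We apply $\p_\theta^j$ to \eqref{hom}, with $j=m-3=97$:
\[
\mu\Delta^2\psi_j=\dv\Big(U\nabla\psi_{j+1}+\sum_{i=0}^j\binom jiQ(\tilde\psi_i,\tilde\psi_{j-i})-\mu F^{(j)}\Big).
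\]
The vector field on the right is $O(1)$ in $L^2$, by \eqref{Q} and Lemmas \ref{lem:low} and \ref{lem:T}. A clamped solution of $\Delta^2\phi=\dv G$ satisfies $\|\nabla^3\phi\|\le C\|G\|$, where $C$ is independent of $R$ by scaling. Thus $\|\nabla\omega_{97}\|\lesssim\ell^{-3}$. Interpolation with \eqref{decay} gives
\begin{equation}\label{gradom}
\|\yy\nabla\omega_j\|\lesssim\ell^{-9/97}\le\ell^{-1/10},\qquad0\le j\le3 .
\end{equation}
Since $\|\omega_3\|\lesssim\ell^{1-}$, it follows that in $\cA$
\[
|\omega_1|+|\omega_2|\lesssim\|\omega_3\|^{1/2}\|\omega_3\|_{H^1}^{1/2}\lesssim\ell^{9/20-},\qquad|\omega-c|\lesssim1 .
\]
By \eqref{ptw}, $|\nabla^2\psi_1|+|\nabla^2\psi_2|\lesssim\ell^{3/7}$ and $|\nabla^2\tilde\psi|\lesssim1$ in $\cA$. Integrating from the wall for $y\le1$, and using \eqref{low:2} for $y\ge1$, we obtain \eqref{fluct}.

We now check Definition \ref{def:adm}. Each derivative falling on $\chi R/r$ or $\be_r$ in \eqref{ah} gains a factor $R^{-1}\lesssim\yy^{-1}$. The bounds above, Lemma \ref{lem:low} and \eqref{ptw} therefore give
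\begin{align*}
&\|\nabla a\|_\infty+[\nabla a]\lesssim1,\qquad[\nabla^2a]\lesssim[\nabla\omega]+1\lesssim\ell^{-1/10},\\
&|a_\theta|\lesssim\ell^{3/7}d,\qquad\|a_\theta\|_\infty+[\nabla a_\theta]\lesssim\ell^{1-}.
\end{align*}
In $\cA$ we have $|\Delta h|\lesssim|\omega_1|+R^{-1}|\nabla\psi_1|+R^{-2}|\psi_1|$, and in $\cC$ we have $|\Delta h|\lesssim R^{-2}$. Hence $[\Delta h]\lesssim\ell^{1-}+R^{-1/2}$. Together with \eqref{ah:1}, these bounds imply \eqref{A:1}--\eqref{A:3} for small $\ell$.
\end{proof}

\subsection{Temperature at Top Order}

The term $V_m\cdot\nabla T$, which is excluded from \eqref{comm:T}, contains $\psi_{m+1}$. We remove it by subtracting from $T_m$ the change of temperature caused by the displacement of the streamlines. This cancellation is of the type used by Masmoudi and Wong \cite{MW}.

\begin{lemma}\label{lem:Ttop}
We have $\|T_m\|_{H^1}\lesssim1$.
\end{lemma}

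\begin{proof}
Write $R\nabla^\perp T=\tau X^\perp+\mathbf k$, where
\[
\tau:=\chi\frac RrT_r,\qquad \mathbf k:=(1-\chi)R\nabla^\perp T-\chi\frac RrT_1\be_r .
\]
By Lemma \ref{lem:T} and \eqref{core:1}, $\|\tau\|_\infty+[\tau]+[\nabla\tau]+[\mathbf k]\lesssim1$. The function $Z:=\tau\psi_m/a$ is odd and vanishes on the wall. Using Hardy's inequality for $\psi_m/y^2$ on $y<1$, we get
\[
\|Z\|_{H^1}\lesssim\|\psi_m/d\|_*+\|\nabla\psi_m/d\|\lesssim1 .
\]
Now $V_m\cdot\nabla T=-\dv(\psi_mR\nabla^\perp T)=-\p_\theta(aZ)-\dv(\psi_m\mathbf k)$. Therefore
\[
\cD(T_m-Z)=\dv(\psi_m\mathbf k-hZ+\nabla Z)-\sum_{i=1}^{m-1}\binom miV_i\cdot\nabla T_{m-i}.
\]
We apply Lemma \ref{lem:D} to $T_m-Z-T^b_m$ and use \eqref{comm:T}.
\end{proof}

\section{Closing the Bootstrap}\label{sec:close}

\subsection{The Non-Radial Part}

\begin{lemma}\label{lem:top}
We have $\|\psi_m\|_\cX\lesssim\ell^2$.
\end{lemma}

\begin{proof}
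Applying $\p_\theta^m$ to \eqref{hom} gives
\[
\cL\psi_m=\dv G,\qquad G=\mu F^{(m)}-\sum_{i=1}^{m-1}\binom miQ(\psi_i,\psi_{m-i}).
\]
Since $\int_0^1(y+\ell)^{-2}dy\le\ell^{-1}$, Lemma \ref{lem:Ttop} and \eqref{Fj} give
\[
\Big\|\frac{\mu F^{(m)}}{d+\ell}\Big\|\lesssim\mu\,\ell^{-1/2}\|T_m\|_{H^1}\lesssim\ell^{5/2}.
\]
For the quadratic terms, let $k=m-i$ and use \eqref{Q}. The first part is bounded by
\[
\|\nabla\psi_i\|_\infty\|\nabla\psi_{k+1}/d\|\lesssim\ell^{3/2-}\ell^{3/2-}.
\]
The second part is bounded by $\|\psi_{i+1}/d\|_\infty\|\nabla^2\psi_k\|$ if $i+1\le m-2$, and by $\|\psi_{i+1}/d\|_*[\nabla^2\psi_k]$ otherwise. Both products are $\lesssim\ell^{2-}\ell^{1-}$. The core contributes $O(R^{-3/2})$. Hence $\|G/(d+\ell)\|\lesssim\ell^{5/2}$, and Proposition \ref{prop:lin} applies by Lemma \ref{lem:adm}.
\end{proof}

\subsection{The Mean Flow}

For $g\in L^2_3$ define
\[
\cG_Rg(y):=\int_0^{\min(y,R/2)}\int_{y'}^R\frac{R(R-s)^2}{(R-y')^3}\,g(s)\,ds\,dy' .
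\]
The kernel is $1+O(s/R)$, so that
\begin{equation}\label{GR}
\|\cG_R-\cG\|_{L^2_3\to Y}\lesssim R^{-1}.
\end{equation}

\begin{lemma}\label{lem:mean}
Let $T^u:=\kappa(4y/R)\re\big(i\Theta[u](y)e^{i\theta}\big)$. Then
\begin{equation}
\|T-T^u\|_{H^1}\lesssim\ell,\qquad\|u-u_*\|_Y\lesssim\ell^{1/2-}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{boot}, $\|u-u_*\|_Y\lesssim\delta$, so $\Theta[u]$ is bounded in every $H^2_n$. In $\cA$ we have $V=uX^\perp+R\nabla^\perp(\psi-\bar\psi)$, and $\Delta-\p_y^2$ has coefficients of size $R^{-1}$. By the equation for $\Theta[u]$ and Lemma \ref{lem:low}, $\|\cD T^u\|\lesssim\ell$. Lemma \ref{lem:D} gives the first claim. Interpolating with \eqref{decay}, we also get $\|\yy^3(T-T^u)\|\lesssim\ell^{1/2}$.

Let $g:=\overline{F\cdot\be_r}$, viewed as a function of $y$ and extended by zero. The mean of $T^u\cos\theta$ is $-\frac12\kappa(4y/R)\im\Theta[u]$. Taylor's formula, and \eqref{core:1} in the core, therefore give
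\begin{equation}\label{g}
\|g-f[u]\|_{L^2_3}\lesssim\|u-u_*\|_Y^2+\ell^{1/2}.
\end{equation}

Integrating \eqref{hom} over the disk of radius $r$ gives $-\frac Rr\overline{\psi_\theta\omega}=\mu(\bar\omega_r+g)$. Moreover
\[
\bar\omega_r=\frac{(r^3\Omega_r)_r}{Rr^2},\qquad\overline{\psi_\theta\omega}=\frac1r\big(r\,\overline{\psi_\theta\psi_r}\big)_r .
\]
Integrating once from the center and once from the wall, we find
\begin{equation}\label{meaneq}
u=\cG_Rg+\int_0^{\min(y,R/2)}\frac{R^2}{\mu r^2}\,\overline{\psi_\theta\psi_r}\,dy' .
\end{equation}
By Lemma \ref{lem:low}, the Reynolds stress $\overline{\psi_\theta\psi_r}=\overline{\psi_1(\psi-\bar\psi)_r}$ is $O(\ell^{7/2-})$. It also equals $r^{-1}\int_0^rs\,\overline{\psi_1(\omega-c)}\,ds$, which is at most $C_n\yy^{-n}$ in $\cA$ by \eqref{decay}. It is therefore $O(\ell^{7/2-}\yy^{-2})$, and the last term of \eqref{meaneq} is $O(\ell^{1/2-})$ in $Y$.

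With \eqref{GR} and \eqref{g}, we conclude that
\[
\|(1-\cK)(u-u_*)\|_Y\lesssim\|u-u_*\|_Y^2+\ell^{1/2-}.
\]
The constant in front of the quadratic term depends only on $u_*$. Since $1-\cK$ is invertible, we absorb this term by fixing $\delta$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
The second bound in \eqref{improved} is Lemma \ref{lem:top}. In $\cA$, the first follows from \eqref{fluct} and Lemma \ref{lem:mean}. In $\cC$, it follows from \eqref{core:2}, since $U=u(R/2)=U_*+O(\ell^{1/2-})$.
\end{proof}

\subsection{Construction of the Solution}

\begin{proof}[Proof of Theorem \ref{thm}]
The hypothesis $\Ra\ge\Pra^{-8}$ is exactly $R\ge\ell^{-6}$. Fix $\ell$ small and such an $R$. Let $\mathcal E$ be the space of even clamped functions in $H^{m+5}(B_R)$. For $\psi\in\mathcal E$, let $\Phi_t(\psi)$ be the clamped solution of
\[
\Delta^2\Phi_t(\psi)=\mu^{-1}V\cdot\nabla\omega-\dv F .
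\]
This map gains one derivative, so it is a compact homotopy on $\mathcal E$. Its fixed points are the even clamped solutions of \eqref{hom}, and they are smooth.

Let $\mathcal O\subset\mathcal E$ be the open set defined by
\[
\sup_{B_R}\,d^{-1}\big(|\nabla(\psi-\psi_*)|+|\nabla\psi_2|\big)<\delta,\qquad\|\psi_m\|_\cX<\ell^2|\log\ell|,\qquad\|\psi\|_{\mathcal E}<M.
\]
Fixed points satisfying \eqref{boot} have $|\nabla\psi|+|T|\lesssim1$. By elliptic regularity they are bounded in $\mathcal E$ by a constant depending on $R$ and $\mu$, and we take $M$ larger than this constant. By Proposition \ref{prop:apriori}, there is then no fixed point on $\p\mathcal O$. The Leray--Schauder degree of $1-\Phi_t$ on $\mathcal O$ is thus independent of $t$.

Let $t=0$. A fixed point in $\mathcal O$ satisfies $\cL\psi_1=0$. By Lemma \ref{lem:adm} and Proposition \ref{prop:lin}, it is radial. For radial functions, \eqref{hom} is equivalent to the affine equation $u=\cG_Rf[u]$. By \eqref{GR} and the invertibility of $1-\cK$, this equation has exactly one solution, and $\|u-u_*\|_Y\lesssim R^{-1}$. The corresponding radial function $\psi^0$ lies in $\mathcal O$.

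Let $\phi$ be in the kernel of the linearization of $1-\Phi_0$ at $\psi^0$. The linearized force is radial and $\cL$ commutes with rotations, so $\cL(\phi-\bar\phi)=0$. By Proposition \ref{prop:lin}, $\phi$ is radial. Its profile then solves the homogeneous version of the affine equation, so $\phi=0$. The degree is therefore $\pm1$, and \eqref{S:1}--\eqref{S:2} has a solution in $\mathcal O$.

It remains to read off the estimates, noting that $\ell^{3/7}=\Pra^{1/7}$. Estimate \eqref{main:2} is contained in \eqref{improved}. Lemma \ref{lem:mean} gives
\[
\frac{\Nus}R=\frac1\pi\|\nabla T\|^2=\int_0^\infty|\Theta[u]'|^2\,dy+O(\ell)=c_*+O(\ell^{1/2-}),
\]
which is \eqref{main:1}. For $W=T-T^u$ we have in $\cA$
\[
|W|\lesssim\|W_\theta\|_{H^1}\lesssim\|W\|_{H^1}^{1/2}\|W_{\theta\theta}\|_{H^1}^{1/2}\lesssim\ell^{1/2}.
\]
With Lemma \ref{lem:mean} and \eqref{core:1}, this proves \eqref{main:3}. Finally, $\operatorname{curl}\bu=R^3\omega$ and $R^3c=2UR^2$, so \eqref{main:4} follows from Lemma \ref{lem:decay}.
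\end{proof}

\appendix

\section{Construction of the Leading Order Profiles}\label{app}

\subsection{The Thermal Profile}

Let $u\approx d$. The form $\int_0^\infty(|W'|^2+iu|W|^2)\,dy$ is coercive in modulus on $H^1_0$. Hence $-\p_y^2+iu$ is an isomorphism from $H^2\cap H^1_0$ onto $L^2$. Conjugation by $(L+y)^n$ changes this operator by $O(1/L)$. Taking $L$ large, we see that it is also an isomorphism from $H^2_n\cap H_0^1$ onto $L^2_n$. The bounds depend only on $n$ and on the constants in $u\approx d$.

Since the operator is affine in $u$, the map $u\mapsto\Theta[u]$ is smooth into each $H^2_n$. The map $\cG:L^2_3\to Y$ is compact, so the operator $\cK$ in \eqref{def:K} is compact.

\begin{proposition}\label{prop:ODE}
Problem \eqref{ODE} has a smooth solution with $u_*\approx d$, such that $u_*-U_*$, $\Theta_*$ and their derivatives decay exponentially. For this solution, $1-\cK$ is invertible on $Y$.
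\end{proposition}

The proof occupies the rest of the appendix. Here a star in the exponent denotes complex conjugation, and $U>0$ is a free parameter.

\subsection{A Convergent Series}

We look for a solution of the form
\begin{equation}\label{ansatz}
u=U\,w(z),\qquad\Theta=2U^2\vartheta(z),\qquad z=\zeta e^{-(1+i)s},\qquad s=y\sqrt{U/2},
\end{equation}
with $\zeta\in\mathbb C$. The differential equations become $\vartheta_{ss}=2iw\vartheta$ and $w_{ss}=2\im\vartheta$. We expand
\[
\vartheta=z+\sum_{j+k\ge2}\vartheta_{jk}z^jz^{*k},\qquad w=1+\sum_{j+k\ge1}w_{jk}z^jz^{*k}.
\]
With $\lambda=j+k+i(j-k)$, the coefficients are determined by
\begin{equation}\label{rec}
(\lambda^2-2i)\,\vartheta_{jk}=2i\,\big((w-1)\vartheta\big)_{jk},\qquad\lambda^2w_{jk}=-i\,(\vartheta_{jk}-\vartheta_{kj}^*).
\end{equation}
The first terms are
\begin{align*}
w&=1-\re z+\tfrac1{24}\re z^2-\tfrac1{10}|z|^2+\cdots,\\
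\vartheta&=z-\tfrac16z^2+\tfrac{1-2i}{10}zz^*+\tfrac5{384}z^3-\tfrac{8+i}{300}z^2z^*-\tfrac{17+31i}{1920}zz^{*2}+\cdots.
\end{align*}
In particular $|\vartheta_{30}|<0.0131$ and $|\vartheta_{21}-\vartheta_{12}^*|=|171+187i|/9600<0.0265$. The cubic part of $\im\vartheta$ is $\im\big(\vartheta_{30}z^3+(\vartheta_{21}-\vartheta_{12}^*)z^2z^*\big)$, and the moduli of these two coefficients sum to less than $0.04$.

Let $\alpha_n=\sum_{j+k=n}|\vartheta_{jk}|$ and $\beta_n=\sum_{j+k=n}|w_{jk}|$. The formulas above give
\[
\alpha_1=\beta_1=1,\qquad\alpha_2\le0.391,\qquad\beta_2\le0.142,\qquad\alpha_3\le0.06,\qquad\beta_3\le0.007.
\]
For $j+k=n$ we have $|\lambda^2|\ge n^2$ and $|\lambda^2-2i|=|\lambda-1-i||\lambda+1+i|\ge n^2-1$. Hence
\[
\alpha_n\le\frac2{n^2-1}\sum_{k=1}^{n-1}\beta_k\alpha_{n-k},\qquad\beta_n\le\frac{2\alpha_n}{n^2}.
\]
This gives $\alpha_4\le0.017$. We claim that
\begin{equation}\label{major}
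\alpha_n\le0.017\cdot5^{4-n}\qquad\text{for all }n\ge1 .
\end{equation}
This holds for $n\le4$. If $n\ge5$ and it holds for all smaller indices, then
\[
\sum_{k<n}5^k\beta_k\le9.43+1.33(n-4)\le\frac{n^2-1}2,
\]
which proves it for $n$. The series therefore converge for $|z|<5$.

Write $z=z_1+iz_2$. For $|z|\le1.1$, \eqref{major} shows that the terms of $\vartheta$ of degree at least four sum to at most $0.032$, with directional derivatives at most $0.125$. For $w$ these bounds are eight times smaller. Adding the cubic terms, we obtain for $|z|\le1.1$
\begin{equation}\label{trunc}
\begin{aligned}
w&=1-z_1-\tfrac7{120}z_1^2-\tfrac{17}{120}z_2^2+\rho_1,&&|\rho_1|\le0.014,\quad|\nabla\rho_1|\le0.042,\\
\im\vartheta&=z_2-\tfrac13z_1z_2-\tfrac15|z|^2+\rho_2,&&|\rho_2|\le0.086,\quad|\nabla\rho_2|\le0.28,\\
\re\vartheta&=z_1-\tfrac1{15}z_1^2+\tfrac4{15}z_2^2+\rho_3,&&|\rho_3|\le0.112 .
\end{aligned}
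\end{equation}

\subsection{Boundary Conditions and Positivity}

The rectangle $\mathcal R=[0.89,0.97]\times[0,0.5]$ lies in $|z|\le1.1$. By \eqref{trunc}, $w>0$ on its left side and $w<0$ on its right side. Likewise $\im\vartheta<0$ on its lower side and $\im\vartheta>0$ on its upper side. The Poincar\'e--Miranda theorem gives $\zeta\in\mathcal R$ with $w(\zeta)=\im\vartheta(\zeta)=0$. Since $\re\vartheta(\zeta)>0.7$, we may take $U=U_*:=(2\vartheta(\zeta))^{-1/2}$. Then \eqref{ansatz} solves \eqref{ODE} and has the stated decay.

On $\mathcal R$, \eqref{trunc} also gives
\begin{equation}\label{jac}
\p_{z_1}w\le-1.06,\qquad\p_{z_2}w\le0.042,\qquad-0.84\le\p_{z_1}\im\vartheta\le0,\qquad\p_{z_2}\im\vartheta\ge0.19 .
\end{equation}
At $s=0$, it follows that
\[
w_s=-(z_1-z_2)\p_{z_1}w-(z_1+z_2)\p_{z_2}w\ge0.39\cdot1.06-1.47\cdot0.042>0.35,
\]
while $w=w_{ss}=0$. For all $s\ge0$,
\[
|w_{sss}|=2|\im\vartheta_s|\le2\sqrt2\cdot1.1\,(1+2.2\alpha_2+0.28)<7 .
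\]
Hence $w\ge0.35s-\frac76s^3\ge0.05s$ for $0\le s\le\frac12$. For $s\ge\frac12$ we have $|z|\le0.67$, and \eqref{trunc} gives $w\ge\frac14$. Thus $u_*\approx d$.

\subsection{Nondegeneracy}

Let $\mathcal N$ be the real vector space of solutions of
\[
\dot\Theta''=iu_*\dot\Theta+i\dot u\Theta_*,\qquad\dot u''=\tfrac12\im\dot\Theta,\qquad\dot u\in L^\infty,\quad\dot\Theta\in H^2_3 ,
\]
with no condition at $y=0$. For such a solution, $\dot u(y)=\dot u(\infty)+\frac12\int_y^\infty(s-y)\im\dot\Theta\,ds$.

We first show that $\dim\mathcal N\le3$. Suppose that $\dot u(\infty)=0$ and $\dot\Theta(y_0)=0$, where $y_0\ge1$. The weighted estimate for $-\p_y^2+iu_*$ on $(y_0,\infty)$ gives
\[
\sup_{y\ge y_0}|\dot u|\le C\,\|(1+y-y_0)^3\Theta_*\|_{L^2(y_0,\infty)}\,\sup_{y\ge y_0}|\dot u|,
\]
with $C$ independent of $y_0$. For large $y_0$, the solution thus vanishes on $[y_0,\infty)$, and hence everywhere. So the map to $(\dot u(\infty),\dot\Theta(y_0))\in\mathbb R\times\mathbb C$ is injective.

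Differentiating \eqref{ansatz} with respect to $U$, $\re\zeta$ and $\im\zeta$ gives three elements of $\mathcal N$. The first has boundary values $(\dot u(0),\dot\Theta(0))=(0,2/U_*)$. By \eqref{jac}, the Jacobian determinant of $(w,\im\vartheta)$ at $\zeta$ is at most
\[
-1.06\cdot0.19+0.042\cdot0.84<0 .
\]
The boundary values of the three elements are therefore linearly independent. So the map $(\dot u,\dot\Theta)\mapsto(\dot u(0),\dot\Theta(0))$ sends $\mathcal N$ onto $\mathbb R\times\mathbb C$, and it must be injective.

If $v=\cK v$, then $(v,\Theta^{\rm lin}v)$ belongs to $\mathcal N$ and has zero boundary values, so $v=0$. Since $\cK$ is compact, $1-\cK$ is invertible. This proves Proposition \ref{prop:ODE}.\qed

\end{document}
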